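\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remar}[prop]{Remark}

\newcommand{\Nm}{{\mathrm N}}
\newcommand{\Nrd}{{\mathrm {Nrd}}}
\newcommand{\tr}{{\mathrm {tr}}}
\newcommand{\Sym}{{\mathrm {Sym}}}
\newcommand{\Frob}{{\mathrm {Frob}}}
\newcommand{\Res}{{\mathrm {Res}}}
\newcommand{\St}{{\mathrm {St}}}
\newcommand{\diag}{{\mathrm {diag}}}
\newcommand{\GL}{{\mathrm {GL}}}
\newcommand{\PGL}{{\mathrm {PGL}}}
\newcommand{\PSL}{{\mathrm {PSL}}}
\newcommand{\SO}{{\mathrm {SO}}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\OO}{{\mathcal O}}
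\newcommand{\UU}{{\mathcal U}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\rhobar}{\overline{\rho}}

\begin{document}
\title[Connectedness of Hecke algebras]{Connectedness of Hecke algebras on definite groups and the modular Rayuela conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a simply connected simple group, compact at infinity, all the Hecke eigensystems of a given weight and type, with unrestricted level at one prime, are linked by chains of congruences. We extend to every even weight, for all sufficiently large prime levels, Mazur's theorem that the Hecke algebra is connected. Applying the method to totally definite quaternion algebras, we prove the modular Rayuela conjecture of Dieulefait and Pacetti over every totally real field: any two Hilbert newforms are joined by a chain of congruences, at each of which a modularity lifting theorem applies in both directions.
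\end{abstract}

\subjclass[2020]{11F33, 11F41, 11F55, 11F80, 11E12}
\keywords{Algebraic modular forms, congruences, Hecke algebras, Hilbert modular forms, positive-definite lattices}

\maketitle

\section{Introduction}
Mazur \cite[II, Proposition 10.6]{Ma} showed that the Hecke algebra of weight $2$ and prime level $N$ has connected spectrum, so that one can pass between any two Galois orbits of newforms by a chain of congruences, modulo varying primes. A non-trivial idempotent would split $J_0(N)$ as a product of principally polarised abelian varieties, which is impossible for a Jacobian. The argument is tied to weight $2$ and to curves. Moreover, since a quotient of a connected ring need not be connected, it says nothing about a subspace cut out by local conditions.

Khare and Wintenberger \cite{KW} used chains of congruences in their proof of Serre's conjecture. There each congruence has to be one to which a modularity lifting theorem applies. A congruence is called \emph{safe} if such a theorem applies in both directions. Dieulefait \cite{Di} constructed safe chains between arbitrary newforms over $\Q$, by reducing the level and weight until he reached a space small enough to compute.

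Dieulefait and Pacetti \cite{DP} conjectured that, over any totally real field $F$, any two irreducible, totally odd, $2$-dimensional residual Galois representations are joined by a safe chain of compatible systems. This is their Rayuela conjecture \cite[Conjecture 1]{DP}. Its modular version \cite[Conjecture 2]{DP} is the same assertion for representations coming from Hilbert newforms. Adapting Mazur's argument, they joined newforms by chains which are not known to be safe. Assuming an unproved lifting theorem, they also moved any two newforms safely into a common space of parallel weight $2$, but were unable to connect them there. Recently Dieulefait and Guill\'an-Rial \cite{DG} obtained a version of this reduction without the assumption. For five real quadratic fields, and forms of odd level and trivial character, they went on to reach explicit spaces, in which they found the safe congruences by computer. As far as we know, the modular conjecture has remained open for every $F\neq\Q$.

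We prove it for every totally real field, with no restriction on level or character, in Theorem \ref{main}. It follows that the full Rayuela conjecture over $F$ is equivalent to Serre's modularity conjecture over $F$ (Corollary \ref{equiv}). We do not prove either of these equivalent statements. Our chains raise the level rather than lowering it, and no computation is involved.

The main ingredient is a connectedness theorem for algebraic modular forms on groups compact at infinity, Theorem \ref{conn}, which allows any weight and prescribed local types. A space of algebraic modular forms has a positive-definite lattice, which is an orthogonal sum over the classes in a genus. A set of eigenforms having no congruences with the others would give a second orthogonal decomposition of this lattice. By a theorem of Eichler \cite{E1} and Kneser \cite{Kn}, the two decompositions are compatible, and strong approximation then shows that the second is trivial. Thus lattices take the place of Mazur's polarised abelian varieties. Since types are allowed, we can work in a space in which \emph{every} congruence is safe.

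In Theorem \ref{conn} the level is allowed to grow at one auxiliary prime. For classical newforms of large prime level we can avoid this. We show in Theorem \ref{primelevel} that there is a bound $N_0$, independent of $k$, such that the Hecke algebra of $S_k^{\mathrm{new}}(\Gamma_0(N))$ is connected for all primes $N\geq N_0$ and all even $k\geq 2$.

In \S 2 we collect what we need about lattices, algebraic modular forms and congruences. In \S 3 we treat newforms of prime level, and in \S 4 general definite groups. After preliminaries in \S 5 on Hilbert modular forms, lifting theorems and types, in \S 6 we give local conditions that force large residual image in every characteristic. The safe chains are constructed in \S 7.

\section{Preliminaries}
\subsection{Positive-definite lattices}
Eichler \cite{E1} and Kneser \cite{Kn} proved that a positive-definite lattice is uniquely an orthogonal sum of indecomposable ones. We use this in the following form.
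\begin{lem}\label{EK}
Any two self-adjoint idempotent endomorphisms $e,e'$ of a positive-definite $\Z$-lattice commute.
\end{lem}
\begin{proof}
The involutions $r=1-2e$ and $r'=1-2e'$ are isometries, so $rr'$ has finite order. Since $rr'\equiv 1\pmod 2$, we have $(rr')^2\equiv 1\pmod 4$. By Minkowski's lemma $(rr')^2=1$, i.e. $rr'=r'r$.
\end{proof}

\subsection{Algebraic modular forms}\label{AMF}
A general reference is \cite{Gr}. Let $F$ be a totally real field, with finite adeles $\A_f$. Let $G$ be a connected reductive group over $F$, with centre $Z$ and derived group $H$. We assume that $H$ is simply connected and absolutely almost simple, and that $H(F\otimes\R)$ is compact.

Let $L\subset\C$ be a totally real or CM number field. A \emph{weight} is an absolutely irreducible algebraic representation $V$ of $\Res_{F/\Q}G$ over $L$, with a $G(F)$-invariant, totally positive-definite Hermitian form $\langle\,,\rangle$. (When $G=H$, every irreducible representation has such a model over a large enough CM field.) Let $K=\prod_vK_v$ be a compact open subgroup of $G(\A_f)$, and $\theta:K\rightarrow L^{\times}$ a smooth character. Choose an $\OO_L$-lattice $\Lambda\subset V$ such that $\Lambda\otimes\widehat{\Z}$ is $K$-stable, and put $\Lambda_g:=V\cap g(\Lambda\otimes\widehat{\Z})$ for $g\in G(\A_f)$. Let $M=M(K,\theta)$ be the $\OO_L$-module of functions $\phi:G(\A_f)\rightarrow V$ such that
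$$\phi(\gamma gk)=\theta(k)\,\gamma\phi(g)\quad(\gamma\in G(F),\ k\in K),\qquad \phi(g)\in\Lambda_g.$$
The class set $X=X_K:=G(F)\backslash G(\A_f)/K$ is finite, say with representatives $g_x$. Each group $\Gamma_g:=G(F)\cap gKg^{-1}$ contains $Z(F)\cap K$ with finite index, and
$$(\phi,\phi'):=\sum_{x\in X}\frac{\langle\phi(g_x),\phi'(g_x)\rangle}{[\Gamma_{g_x}:Z(F)\cap K]}$$
is a totally positive-definite Hermitian form on $M$.

Let $V_g:=\{\phi(g):\phi\in M\otimes\Q\}$. We call $K$ \emph{small} if, for some place $u$, the image of $K_u$ in the adjoint group is torsion-free. Then $\Gamma_g=Z(F)\cap K$ for all $g$. This group acts on $V$ by scalars, so if $K$ is small and $M\neq 0$ then $V_g=V$ for all $g$.

\begin{prop}\label{local}
Let $e$ be a self-adjoint idempotent endomorphism of the $\OO_L$-module $M$. Then for each $g\in G(\A_f)$ there is an idempotent endomorphism $\epsilon(g)$ of $V_g$ such that $(e\phi)(g)=\epsilon(g)\phi(g)$ for all $\phi\in M$.
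\end{prop}
\begin{proof}
The form $\tr_{L/\Q}(\,,)$ makes $M$ a positive-definite $\Z$-lattice. Let $p_x$ be multiplication by the characteristic function of the class $x$ of $g$. It is a self-adjoint idempotent, so it commutes with $e$, by Lemma \ref{EK}. If $\phi(g)=0$ then $p_x\phi=0$, so $p_xe\phi=0$ and $(e\phi)(g)=0$. Hence $(e\phi)(g)$ depends only on $\phi(g)$.
\end{proof}

\subsection{Congruences}\label{congs}
Let $\Sigma$ be a finite set of finite places, outside which $K_v$ is hyperspecial and $\theta|_{K_v}$ is trivial. The Hecke operators $[K_vtK_v]$, for $v\notin\Sigma$, act on $M\otimes\Q$ and commute. The adjoint of $[K_vtK_v]$ is $[K_vt^{-1}K_v]$. Hence their eigenvalues lie in a CM field, and after enlarging $L$ we may write $M\otimes\Q$ as an orthogonal sum of simultaneous eigenspaces. We refer to the corresponding systems of eigenvalues $T\mapsto a(T)$ as \emph{eigensystems}.

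It will be useful to allow also a set $\UU$, possibly empty, of further endomorphisms of $M$, each of which acts by a scalar $a(U)$ on each eigenspace. Let $\lambda$ be a prime of $\Qbar\subset\C$, above a rational prime $\ell$. The members of $\UU$, and the Hecke operators at places $v\notin\Sigma$ with $v\nmid\ell$, preserve $M\otimes\Z_{\ell}$. We say that $a$ and $a'$ are \emph{congruent} mod $\lambda$ if $a(T)\equiv a'(T)\pmod{\lambda}$ for all these operators.

\begin{lem}\label{integral}
Let $\Pi_1$ be a set of eigensystems of $M$, none of which is congruent, modulo any $\lambda$, to an eigensystem of $M$ outside $\Pi_1$. Then the orthogonal projection $e$ onto the sum of the eigenspaces for $\Pi_1$ preserves $M$.
\end{lem}
\begin{proof}
For each $\lambda$, the operators just listed generate a finite commutative $\OO_{L,\lambda}$-algebra of endomorphisms of $M\otimes_{\OO_L}\OO_{L,\lambda}$. It is a product of local rings, one for each congruence class of eigensystems mod $\lambda$, and $e$ is the sum of the identity elements of some of these factors. Thus $e$ preserves every completion of $M$.
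\end{proof}

\section{Newforms of prime level}
For $N$ prime and $k$ even, let $\TT_k(N)$ be the ring generated by all the Hecke operators $T_n$ acting on $S_k^{\mathrm{new}}(\Gamma_0(N))$.

\begin{thm}\label{primelevel}
There is a constant $N_0$ such that $\mathrm{Spec}\,\TT_k(N)$ is connected for every prime $N\geq N_0$ and every even $k\geq 2$.
\end{thm}
\begin{proof}
The case $k=2$ is Mazur's, so let $m:=(k/2)-1>0$. Let $B$ be the definite quaternion algebra over $\Q$ of discriminant $N$, with maximal order $R$. Write $B^0$ and $R^0$ for the elements of trace zero. In \S\ref{AMF} take $G=B^{\times}$, $K=\widehat{R}^{\times}$, $\theta=1$, $L=\Q$, $V$ the harmonic part of $\Sym^mB^0$, and $\Lambda=V\cap\Sym^mR^0$. Define
$$(T_n\phi)(g):=n^m\sum_h\phi(gh),$$
where $h$ runs over the elements of $\widehat{R}/\widehat{R}^{\times}$ with $\Nrd(h)\in n\widehat{\Z}^{\times}$. These operators are self-adjoint, and they preserve $M$ because $nh\widehat{R}^0h^{-1}=h\widehat{R}^0\overline{h}\subset\widehat{R}^0$. By a theorem of Eichler \cite{E2}, the ring they generate is $\TT_k(N)$. Let $e$ be an idempotent of this ring, and $\epsilon$ the function given by Proposition \ref{local}. We must show that $e$ is $0$ or $1$. The constants $c_i$ below are positive and absolute.

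\textbf{Step 1: a large simple subgraph.} Put $R_g:=B\cap g\widehat{R}g^{-1}$. Call the class of $g$ \emph{exceptional} if $R_g$ contains a non-rational element of norm at most $4$. Such an element generates a quadratic order of discriminant at least $-16$. By Eichler's formula for optimal embeddings \cite[Chapter 30]{Vo}, there are at most $c_1$ exceptional classes.

Suppose that $g$ is not exceptional. Then $R_g^{\times}=\{\pm1\}$, and $g$ and its three $2$-neighbours $gh$ (those occurring in $T_2$) lie in four different classes. Indeed, a coincidence would give a non-rational element of $R_g$ of norm $2$ or $4$.

The $2$-neighbour graph on $X$ is connected, and its non-trivial eigenvalues are those of $T_2$ on $S_2(\Gamma_0(N))$, so are at most $2\sqrt{2}<3$. Hence any subset $W\subset X$ having at most half the total mass has at least $c_2\#W$ edges leaving it. Remove the exceptional classes. In total at most $3c_1$ edges leave the components of what remains. Since $\#X\sim N/12$, for large $N$ one of these components, $Y$, satisfies $\#(X\setminus Y)\leq c_3$. It is a simple graph with at least $(3\#Y-3c_1)/2$ edges, so for large $N$ its fundamental group is free of rank at least $2$.

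\textbf{Step 2: $\epsilon$ is constant on $Y$.} Suppose that $g$ and a $2$-neighbour $gh$ both have classes in $Y$. For $\phi\in M\otimes\Q$ supported on the class of $gh$, the value $\phi(gh)\in V$ is arbitrary, and $(T_2\phi)(g)=2^m\phi(gh)$. So $eT_2=T_2e$ gives $\epsilon(g)=\epsilon(gh)$.

By strong approximation, $X$ is the quotient of the Bruhat--Tits tree at $2$ by $R[1/2]^{\times}/\Z[1/2]^{\times}$. This group acts freely, without inversions, on the inverse image of $Y$. A component of the inverse image is therefore a universal cover of $Y$, and its stabiliser $\Delta$ is a non-abelian free group. The function $\epsilon$ is constant on this component, and $\epsilon(\gamma g)=\gamma\epsilon(g)\gamma^{-1}$, so its value commutes with $\Delta$. Proper closed subgroups of $\SO(3)$ are virtually abelian, so $\Delta$ is dense in $\SO(3)$. By Schur's lemma the value is $0$ or $1$. Replacing $e$ by $1-e$ if necessary, we may suppose that every member of $eM$ vanishes on $Y$.

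\textbf{Step 3: $eM=0$.} Suppose that $\phi\in eM$ and $\phi(g)\neq0$. Fix a prime $\ell>30c_3$, and let $N>8\ell^6$. In the tree at $\ell$, a vertex at distance $j$ from $g$ and in the class $x$ has the form $\gamma g_x$. Here $\gamma$ belongs to the lattice $I:=B\cap g\widehat{R}g_x^{-1}$, and the integral quadratic form $Q:=\Nrd/\Nrd(I)$ takes the value $\ell^j$ at $\gamma$.

The form $Q$ has rank $2$ modulo $N$, so the Gram determinant of any three vectors of $I$ is divisible by $N$. If they all have $Q\leq\ell^2$, this determinant is at most $(2\ell^2)^3$, so it vanishes. Thus the vectors with $Q\leq \ell^2$ lie in a binary sublattice. A positive-definite integral binary form represents $n$ at most $6d(n)$ times, where $d$ is the divisor function. Hence at most $(12+18)c_3$ vertices at distance $1$ or $2$ from $g$ have classes outside $Y$.

It follows that $g$ has an $\ell$-neighbour $g'$ such that $g'$, and all its $\ell$-neighbours other than $g$, have classes in $Y$. Then $(T_{\ell}\phi)(g')=\ell^m\phi(g)\neq0$. This is a contradiction, since $T_{\ell}\phi\in eM$.
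\end{proof}

\section{Chains of congruences on definite groups}
We return to the general situation of \S\ref{AMF}. Fix a place $u\in\Sigma$ such that $H(F_u)$ is not compact. Fix $K^u=\prod_{v\neq u}K_v$ and a smooth character $\theta$ of $K^u$, extended trivially to each $K_u$. Put
$$M_{\infty}:=\bigcup_{K_u}M(K^uK_u,\theta)\otimes_{\OO_L}\C,$$
where $K_u$ runs over sufficiently small compact open subgroups. The group $G(F_u)$ acts on $M_{\infty}$ by right translation, preserving each eigenspace. Let $\Pi$ be the set of eigensystems occurring. Let $\UU$ be a set of endomorphisms of $M_{\infty}$, satisfying the conditions of \S\ref{congs} at each level, and each acting by a single scalar on each eigenspace of $M_{\infty}$.

The group $C:=G(\A_f)/G(F)H(\A_f)K^uG(F_u)$ is finite and abelian. Multiplication by a character $\chi$ of $C$ takes the eigenspace for $a\in\Pi$ to that for an eigensystem $a\otimes\chi\in\Pi$.

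\begin{thm}\label{conn}
Suppose that some $a_0\in\Pi$ satisfies $a_0\otimes\chi\neq a_0$ for every non-trivial character $\chi$ of $C$. Then any two members of $\Pi$ are joined by a finite chain in $\Pi$, consecutive members of which are congruent modulo some prime.
\end{thm}
When $G=H$ the group $C$ is trivial, and there is no condition to check.
\begin{proof}
Let $\Pi_1$ be the set of eigensystems that can be joined to $a_0$. Let $e$ be the projection of $M_{\infty}$ onto the sum of their eigenspaces, along the others. It commutes with $G(F_u)$. Lemma \ref{integral} and Proposition \ref{local} apply at each level (with $L$ depending on the level). Once $K_u$ is small enough we have $V_g=V$ for all $g$, so the functions $\epsilon$ at different levels agree. We obtain idempotents $\epsilon(g)$ of $V\otimes_L\C$ such that
$$(e\phi)(g)=\epsilon(g)\phi(g)\qquad\text{for all }\phi\in M_{\infty},\ g\in G(\A_f).$$
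From the transformation law of $\phi$, and the fact that $e$ commutes with right translation by $G(F_u)$, we get
\begin{equation}\label{equivariance}
\epsilon(\gamma gk)=\gamma\epsilon(g)\gamma^{-1}\qquad(\gamma\in G(F),\ k\in K^uG(F_u)).
\end{equation}

By strong approximation \cite[Theorem 7.12]{PR}, $H(F)$ is dense in the adelic points of $H$ away from $u$ and infinity. Hence $\Delta_g:=H(F)\cap gK^uG(F_u)g^{-1}$ is dense in an open subgroup of $H(F\otimes\Q_p)$, for any prime $p$ not below $u$, and so it is Zariski dense in $\Res_{F/\Q}H$. By (\ref{equivariance}), $\epsilon(g)$ commutes with $\Delta_g$. Since $\Res_{F/\Q}H$ acts absolutely irreducibly on $V$, $\epsilon(g)$ is a scalar, $0$ or $1$.

In particular $\epsilon$ is left-invariant under $G(F)$. Strong approximation also gives $H(\A_f)g\subset H(F)gK^uG(F_u)$, so $\epsilon$ is a function on $C$. Write $\epsilon=\sum_{\chi}c_{\chi}\chi$, and let $\phi$ be an eigenvector for $a_0$. Then $\phi=e\phi=\sum_{\chi}c_{\chi}\,\chi\phi$. By hypothesis the $\chi\phi$ lie in distinct eigenspaces, so $c_1=1$ and $c_{\chi}=0$ for $\chi\neq1$. Thus $e=1$ and $\Pi_1=\Pi$.
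\end{proof}

\section{Preliminaries on Hilbert modular forms}
\subsection{Galois representations}\label{galois}
From now on a \emph{newform} is a cuspidal automorphic representation $\pi$ of $\GL_2$ over $F$, generated by a holomorphic Hilbert modular form whose weights are at least $2$ and of the same parity. We say that $\pi$ has \emph{weight two} if all its weights are $2$ and its central character has finite order. Attached to $\pi$ is a strictly compatible system of irreducible, totally odd representations $\rho_{\pi,\lambda}$ of $G_F:=\mathrm{Gal}(\overline{F}/F)$, with semisimplified reductions $\rhobar_{\pi,\lambda}$. Local-global compatibility holds at all finite places; see \cite{Ta,Sk} and the references there.

For a finite place $v$, write $\OO_v$, $\varpi$ and $k_v$ for the local integers, a uniformiser and the residue field, and $\Nm v:=\#k_v$. We use the following facts, in which $\lambda\mid\ell$.
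\begin{enumerate}
\item For a given $\pi$, and $\ell$ in a set of Dirichlet density $1$, the restriction of $\rhobar_{\pi,\lambda}$ to $G_{F(\zeta_{\ell})}$ is irreducible for every $\lambda\mid\ell$ \cite[Proposition 5.3.2]{BLGGT}.
\item If $\ell$ is unramified in $F$ and $\rhobar_{\pi,\lambda}$ is irreducible, then it also arises from a newform of weight two \cite[\S 2]{BDJ}.
\item If $\pi$ has weight two and $v\mid\ell$, then $\rho_{\pi,\lambda}$ is potentially semistable at $v$, with Hodge--Tate weights $\{0,1\}$. It is potentially Barsotti--Tate unless $\pi_v$ is special, and Barsotti--Tate if $\pi_v$ is unramified. If $\pi_v$ is supercuspidal, it is not potentially ordinary. If $\pi_v$ is a principal series $\pi(\mu_1,\mu_2)$, it is potentially ordinary if and only if one of the algebraic integers $(\Nm v)^{1/2}\mu_i(\varpi)$ is a unit at $\lambda$.
\end{enumerate}

\subsection{Safe congruences}
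We call $\rhobar:G_F\rightarrow\GL_2(\overline{\FF}_{\ell})$ \emph{large} if its projective image is conjugate to $\PSL_2(\FF_{\ell^r})$ or $\PGL_2(\FF_{\ell^r})$, with $\ell^r\geq7$. Newforms $\pi$ and $\pi'$ are \emph{safely congruent} mod $\lambda$ if $\rhobar_{\pi,\lambda}\simeq\rhobar_{\pi',\lambda}=:\rhobar$ and one of the following holds.
\begin{enumerate}
\item[(S1)] $\ell\geq7$ is unramified in $F$, and $\rhobar|_{G_{F(\zeta_{\ell})}}$ is irreducible. At each $v\mid\ell$, each of $\rho_{\pi,\lambda}$ and $\rho_{\pi',\lambda}$ is either potentially Barsotti--Tate, or crystalline with Hodge--Tate weights in an interval of length $\ell-2$.
\item[(S2)] $\ell$ is odd, $\rhobar$ is large, and both forms have weight two.
\item[(S3)] $\ell=2$, $\rhobar$ is large, and both forms have weight two. Both $\rho_{\pi,\lambda}$ and $\rho_{\pi',\lambda}$ are potentially Barsotti--Tate at every $v\mid 2$, and they are potentially ordinary at the same places $v\mid2$.
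\end{enumerate}
These conditions are symmetric, and each contains the hypotheses of a published theorem deducing the modularity of one lift of $\rhobar$ from that of the other. For (S1) it is \cite[Theorem 4.2.1]{BLGGT}, stated for totally real fields in \cite[Theorem 3.3]{DP}. The local representations are potentially diagonalisable, by \cite[Lemma 1.4.3]{BLGGT} and \cite[Lemma 4.4.1]{GK}. For (S3) it is a theorem of Kisin \cite[Theorem 3.3.5]{Ki}. For (S2) it is the last assertion of the following theorem of Breuil and Diamond \cite[Th\'eor\`eme 3.2.2]{BD}.

\begin{prop}\label{BD}
Let $\ell$ be odd. Suppose that $\rhobar$ comes from a newform, is irreducible on $G_{F(\zeta_{\ell})}$, and is large if $\ell=5$. Let $\delta$ be a lift of $\det\rhobar$ which is the cyclotomic character times a character of finite order. Let $\Sigma$ be a finite set of finite places, containing those above $\ell$ and those where $\rhobar$ or $\delta$ ramifies. For each $v\in\Sigma$ let $\rho_v$ be a lift of $\rhobar|_{G_{F_v}}$ of determinant $\delta$, potentially semistable with Hodge--Tate weights $\{0,1\}$ if $v\mid\ell$.

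Then $\rhobar$ has a lift of determinant $\delta$, unramified outside $\Sigma$ and potentially semistable with Hodge--Tate weights $\{0,1\}$ above $\ell$, with the same inertial type and monodromy as $\rho_v$ at each $v\in\Sigma$. Every such lift comes from a newform of weight two.
\end{prop}

\subsection{Local types}\label{types}
We need three kinds of pairs $(K_v,\theta_v)$, each consisting of a compact open subgroup of $\GL_2(F_v)$ and a character of it. Let $\psi$ be a non-trivial additive character of $k_v$, and let $\pi_v$ be a local component of a newform of weight two.

\textbf{Type $\mathrm{U}$.} Let $v\nmid2$, and choose $b\in M_2(k_v)$ of trace zero, with irreducible characteristic polynomial. Put $K_v:=1+\varpi M_2(\OO_v)$ and $\theta_v(1+\varpi x):=\psi(\tr(b\overline{x}))$. If $\pi_v$ contains $\theta_v$ then it is supercuspidal. Its Langlands parameter is induced from a character $\xi$ of the unramified quadratic extension of $F_v$, and the ratio of $\xi$ to its conjugate is non-trivial on wild inertia \cite[\S\S 15, 19, 34]{BH}.

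\textbf{Type $\mathrm{R}_n$.} For any $v$ and $n\geq1$, let $K_v$ be the group of matrices
$$k=\begin{pmatrix}1+\varpi^{n+1}a&\varpi^nb\\ \varpi^{n+1}c&1+\varpi^{n+1}d\end{pmatrix},\qquad a,b,c,d\in\OO_v,$$
and put $\theta_v(k):=\psi(\overline{b}+\overline{c})$. This is a ramified simple stratum, so if $\pi_v$ contains $\theta_v$ then it is supercuspidal \cite[\S\S 13--15]{BH}. Any given $\pi_v$ has a $K_v$-fixed vector once $n$ is large.

In both of these cases $\theta_v$ is trivial on scalars, and its order is the residue characteristic. So it is congruent to the trivial character modulo any $\lambda$ of that characteristic.

\textbf{Type $\mathrm{P}$.} Let $\chi_1,\chi_2$ be characters of $\OO_v^{\times}$, and let $n\geq1$ be at least the conductor exponent of $\chi_2/\chi_1$. Put
$$K_v:=K_0(v^n),\qquad\theta_v(k):=\chi_1(\det k)\,(\chi_2/\chi_1)(d)\quad\text{for }k=\begin{pmatrix}a&b\\c&d\end{pmatrix}.$$
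The vectors transforming by $\theta_v$ are preserved by the operators
$$U_v:=\sum_{a\bmod\varpi}\begin{pmatrix}\varpi&a\\0&1\end{pmatrix},\qquad U_v':=\sum_{a\bmod\varpi}\begin{pmatrix}1&0\\a\varpi^n&\varpi\end{pmatrix}.$$
If $\pi_v=\pi(\mu_1,\mu_2)$ with $\mu_i|_{\OO_v^{\times}}=\chi_i$, then it has such a vector with $U_v$-eigenvalue $\alpha_v:=(\Nm v)^{1/2}\mu_1(\varpi)$.

We say that the pair is of type $\mathrm{P}$ when $n$ is \emph{equal} to the conductor exponent of $\chi_2/\chi_1$. In that case, conversely, any $\pi_v$ containing $\theta_v$ is a principal series of this form, and it contains $\theta_v$ exactly once. All this is the theory of newvectors \cite{Ca}, applied to a twist of $\pi_v$. Since $U_v'$ is the adjoint of $U_v$ times a central element, its eigenvalue on this line is $\beta_v:=(\Nm v)^{1/2}\mu_2(\varpi)$, which is a root of unity times $\overline{\alpha_v}$.

Finally, if $\pi_v$ is not special, then it contains an irreducible representation of $\GL_2(\OO_v)$ that occurs in no special representation \cite{He}.

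\subsection{Changing the type}\label{change}
Let $B$ be a totally definite quaternion algebra over $F$. In \S\ref{AMF} take $G=B^{\times}$, with $V$ trivial. By the Jacquet--Langlands correspondence, the smooth functions on $G(F)\backslash G(\A_f)$ are the direct sum of some characters and of representations $\pi^B$, one for each newform $\pi$ of weight two that is discrete series at the finite places ramified in $B$. We call these the newforms \emph{on $B$}. The Galois representations attached to the characters are reducible.

The following is standard. For its use to produce congruences with forms that are supercuspidal above $\ell$, compare \cite[\S 7]{Sc}.

\begin{lem}\label{DS}
Let $\pi$ be a newform on $B$, with $\rhobar_{\pi,\lambda}$ irreducible. Let $K$ be small, and let $\sigma$ be an irreducible representation of $K$ contained in $\pi^B$. Let $\sigma'$ be a finite-dimensional smooth representation of $K$, on which $K\cap\A_f^{\times}$ acts by the same scalars, and with the same composition factors mod $\lambda$. Then there is a newform $\pi'$ on $B$, containing a constituent of $\sigma'$, such that $\rhobar_{\pi',\lambda}\simeq\rhobar_{\pi,\lambda}$.

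Suppose in addition that $\sigma$ and $\sigma'$ are characters, and that at the places $v$ in some set both are characters of $K_0(v^n)$ as in \S\ref{types}. If $\pi^B$ has a $\sigma$-vector which is an eigenvector for these $U_v$, then we may take $\pi'^B$ to have a $\sigma'$-vector which is an eigenvector with congruent eigenvalues.
\end{lem}
\begin{proof}
The group $F^{\times}\cap K$ acts trivially on $\sigma$, hence on $\sigma'$. For a smooth $K$-module $A$ on which it acts trivially, consider the functions $\phi:G(F)\backslash G(\A_f)\rightarrow A$ with $\phi(gk)=k^{-1}\phi(g)$. Since $K$ is small, they form a module isomorphic to $A^X$, so this is an exact functor of $A$. Apply it to $\lambda$-adic lattices in the duals of $\sigma$ and $\sigma'$, and to their reductions. We find that the reduction of the eigensystem of $\pi$ occurs in the mod $\lambda$ space for $\sigma'$. It lifts to characteristic $0$, by the lemma of Deligne and Serre \cite[Lemme 6.11]{DS}. The lift does not belong to a character of $G(\A_f)$, because $\rhobar_{\pi,\lambda}$ is irreducible.

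In the second situation the two mod $\lambda$ spaces are equal, with the same operators $U_v$. So we may include the $U_v$ in the commuting family to which the lifting lemma is applied.
\end{proof}

In applications, $\sigma$ and $\sigma'$ will be tensor products of local factors, and we shall mention only the factors that matter. At the other places both are trivial, with $K_v$ small enough to fix a vector of $\pi^B_v$. We take $K_v=\GL_2(\OO_v)$ wherever the form is to remain unramified, and we make $K$ small by shrinking it at a fixed place $u\mid3$.

\section{Large residual images}\label{big}
We use a wildly ramified variant of the good dihedral primes of Khare and Wintenberger \cite{KW}. Two such primes are needed, so that each takes care of the characteristic of the other.

Let $S$ be the set of places of $F$ above a finite set of rational primes. We require this set to include $2,3,5$ and the primes ramified in $F$, and the ring $\OO_{F,S}$ of $S$-integers to be principal. We choose two further primes $q_1\neq q_2$, not below $S$, and write $Q_i$ for the set of places above $q_i$.
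\begin{enumerate}
\item The prime $q_1$ splits completely in $F\bigl(\sqrt{\OO_{F,S}^{\times}}\,\bigr)$.
\item The prime $q_2$ splits completely in $F\bigl(\sqrt{\OO_{F,S\cup Q_1}^{\times}}\,\bigr)$, and in the ray class field of $F$ of modulus $q_1\OO_F$.
\end{enumerate}
At each stage the admissible primes have positive density. Each prime in $Q_2$ has a generator congruent to $1$ mod $q_1$, and these generators, together with the $S$-units, generate the $(S\cup Q_2)$-units. Hence, for both orderings $(i,j)$ of $\{1,2\}$, every $(S\cup Q_j)$-unit is a square at every place in $Q_i$. Since $\OO_{F,S\cup Q_j}$ is principal, it follows that
\begin{equation}\label{split}
\begin{gathered}
\text{every $v\in Q_i$ splits in every quadratic extension of $F$}\\
\text{that is unramified at the finite places outside $S\cup Q_j$.}
\end{gathered}
\end{equation}
Fix a pair of type $\mathrm{U}$ at each place in $Q_1\cup Q_2$.

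\begin{prop}\label{large}
Let $\pi$ be a newform of weight two, unramified outside $S\cup Q_1\cup Q_2$. Suppose that, for some $i$, it contains the type $\mathrm{U}$ at every place in $Q_i$. Then $\rhobar_{\pi,\lambda}$ is large for every $\lambda\nmid q_i$.
\end{prop}
\begin{proof}
Let $\lambda\mid\ell$ and $v\in Q_i$. Wild inertia at $v$ is a pro-$q_i$ group, so reduction mod $\lambda$ is injective on its image. Hence $\rhobar_{\pi,\lambda}|_{G_{F_v}}$ is irreducible. The projective image of inertia is cyclic, of order divisible by $q_i\geq7$, and Frobenius acts on it by inversion. By Dickson's classification, either $\rhobar_{\pi,\lambda}$ is large or its projective image is dihedral.

Suppose the latter, and let $E/F$ be the quadratic extension cut out by the subgroup of rotations. For $v\in Q_i$, inertia maps into the rotations and the decomposition group has non-abelian image, so $v$ is inert in $E$. We shall contradict (\ref{split}) by showing that $E/F$ is unramified at every finite $v\notin S\cup Q_1\cup Q_2$.

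This is clear unless $v\mid\ell$. In that case $\ell\geq7$ is unramified in $F$, and $\rho_{\pi,\lambda}$ is Barsotti--Tate at $v$. The dihedral group has order prime to $\ell$, so the projective image of inertia at $v$ is cyclic. If $E/F$ were ramified at $v$, this image would contain a reflection, so would have order $2$.

Let $m:=2[F_v:\Q_{\ell}]$, and let $\omega$ be a fundamental character of tame inertia, of order $\ell^m-1$. By a theorem of Raynaud \cite[Corollaire 3.4.4]{Ra}, each of the two characters of inertia in $\rhobar_{\pi,\lambda}$ has the form $\omega^{\sum a_t\ell^t}$, with $0\leq t<m$ and $a_t\in\{0,1\}$. Their product is the cyclotomic character $\omega^{\sum\ell^t}$. So their ratio is $\omega^s$, where $s=\sum\pm\ell^t$. But
$$0<2|s|\leq\frac{2(\ell^m-1)}{\ell-1}<\ell^m-1,$$
so the ratio has order greater than $2$. Hence $E/F$ is unramified at $v$.
\end{proof}

\section{Safe chains over totally real fields}
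\begin{thm}\label{main}
Let $\pi$ and $\pi'$ be newforms over a totally real field $F$. There are newforms $\pi=\pi_0,\pi_1,\ldots,\pi_r=\pi'$ and primes $\lambda_1,\ldots,\lambda_r$ such that $\pi_{i-1}$ and $\pi_i$ are safely congruent mod $\lambda_i$, for $1\leq i\leq r$.
\end{thm}
The compatible systems attached to the $\pi_i$ form the chain required by \cite[Conjecture 2]{DP}.
\begin{proof}
We repeatedly replace the two forms by others, joined to them by safe chains, until they lie in a common space to which Theorem \ref{conn} applies.

\textbf{Step 1: weight two.} By \S\ref{galois}(1), we may choose $\lambda\mid\ell$ such that both residual representations are irreducible on $G_{F(\zeta_{\ell})}$. We may take $\ell\geq7$ to be unramified in $F$, prime to both levels, and so large that the Hodge--Tate weights of each form lie in an interval of length $\ell-2$. By \S\ref{galois}(2), the two residual representations come from newforms of weight two.

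Consider the finite Galois extension of $F$ cut out by the two residual representations, the $\ell$-th roots of unity, and the central characters of these forms of weight two. Choose a place $w\nmid30\ell$, at which these forms are unramified, whose Frobenius element in this extension is a complex conjugation. Then $\Nm w\equiv-1\pmod{\ell}$, and $\Frob_w$ has eigenvalues $\pm1$ in both residual representations. The central characters are totally even, so both $\ell$-adic determinants restrict to the cyclotomic character on $G_{F_w}$. A ramified extension of the trivial character by the cyclotomic character, with cocycle divisible by $\ell$, is therefore a local lift at $w$ with the right determinant. At the other places we use the local lifts provided by the forms of weight two. By Proposition \ref{BD}, both residual representations come from newforms of weight two that are special at $w$.

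Let $B$ be the totally definite quaternion algebra over $F$ whose set of finite ramified places is empty or $\{w\}$, according as $[F:\Q]$ is even or odd. These last forms are on $B$. Apply Lemma \ref{DS} to them, replacing the trivial character by the type $\mathrm{R}_n$ at every $v\mid\ell$, for some large $n$. We get newforms on $B$ which are supercuspidal above $\ell$. By (S1), they are safely congruent to $\pi$ and $\pi'$ respectively.

\textbf{Step 2: large images.} Choose $S$ as in \S\ref{big}, containing $w$ and all the places at which either of our current forms ramifies. Choose $q_1$ and then $q_2$ as there. By \S\ref{galois}(1), we may also require that the residual representations of both forms, in characteristic $q_1$, be irreducible on $G_{F(\zeta_{q_1})}$.

Apply Lemma \ref{DS} with $\lambda\mid q_1$, to introduce the type $\mathrm{U}$ at the places in $Q_1$. These congruences are safe by (S1). Apply it again with $\lambda\mid q_2$, keeping the types at $Q_1$ and introducing those at $Q_2$. These congruences are safe by Proposition \ref{large} and (S2).

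Call a newform on $B$ \emph{good} if it is unramified outside $\Sigma:=S\cup Q_1\cup Q_2$ and contains the type $\mathrm{U}$ at every place in $Q_1\cup Q_2$. Both our forms are now good. We impose these conditions in all that follows, so every form we meet from now on is good. By Proposition \ref{large}, a good form has large residual image for \emph{every} $\lambda$. In particular it has no non-trivial self-twist, and by (S2) any congruence between good forms in odd characteristic is safe. It remains to deal with characteristic $2$. In Steps 3 to 5 we treat the two forms separately, writing $\pi$ for the current one.

\textbf{Step 3: removing special components above $2$.} Suppose that $v\mid2$ and that $\pi_v$ is the twist of the Steinberg representation by $\chi\circ\det$. Then $\pi_v$ contains the representation $\sigma_v:=\St\otimes(\chi\circ\det)$ of $\GL_2(\OO_v)$, where $\St$ is the Steinberg representation of $\GL_2(k_v)$.

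Let $\ell$ be a prime factor of the odd number $\Nm v+1$. Let $\Theta$ be the cuspidal representation of $\GL_2(k_v)$ attached to a character of order $\ell$ of the multiplicative group of the quadratic extension of $k_v$. It has trivial central character, and the characters of $\St$ and $1\oplus\Theta$ agree on $\ell$-regular elements. So we may apply Lemma \ref{DS}, with $\lambda\mid\ell$ and $\sigma_v':=(1\oplus\Theta)\otimes(\chi\circ\det)$. At each place above $2$ where $\pi$ is not special, we keep a representation as in the last paragraph of \S\ref{types}.

At $v$ the new form is either a twist of an unramified representation or supercuspidal. So it has fewer special places above $2$, and the congruence is safe because $\ell$ is odd. Repeating this, we may suppose that $\pi$ is not special at any $v\mid2$.

\textbf{Step 4: deep types above $2$.} Fix $\lambda\mid2$, and let $P$ be the set of $v\mid2$ at which $\rho_{\pi,\lambda}$ is potentially ordinary. For $v\in P$, write $\pi_v=\pi(\mu_1,\mu_2)$, ordered so that $\alpha_v$ is a unit at $\lambda$, and put $\chi_i:=\mu_i|_{\OO_v^{\times}}$. Choose a character $\eta_v$ of $\OO_v^{\times}$, of $2$-power order, such that the conductor exponent $n_v$ of $\eta_v^2$ exceeds that of $\chi_2/\chi_1$. We take the $n_v$ so large that
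\begin{equation}\label{deep}
\sum_{v\in P}2(\Nm v)^{1-n_v}<1.
\end{equation}
The characters of $K_0(v^{n_v})$ attached to $(\chi_1,\chi_2)$ and to $(\chi_1\eta_v,\chi_2\eta_v^{-1})$ are congruent mod $\lambda$ and agree on scalars. The second is of type $\mathrm{P}$.

Apply Lemma \ref{DS}, including the $U_v$ for $v\in P$, to replace the first character by the second at each $v\in P$, and to introduce a type $\mathrm{R}_n$ at the other places above $2$. The new form is a principal series with $\alpha_v$ a unit at each $v\in P$, and is supercuspidal at the other places above $2$. So the congruence is safe by (S3).

\textbf{Step 5: leaving the ordinary locus.} Let $(K^u,\theta)$ be the level and character just obtained, away from $u$, and let $\Pi$ be as in \S 4. A character of $G(\A_f)$ cannot contain the type $\mathrm{U}$. So, by strong multiplicity one, we may identify $\Pi$ with a set of good newforms. Take $\UU:=\{U_v,U_v':v\in P\}$. These operators are sums of right translations, so they preserve integrality. They act on each eigenspace by the scalars $\alpha_v$ and $\beta_v$.

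Suppose that two members of $\Pi$ are congruent, in the sense of \S\ref{congs}, modulo any prime above $2$. Then their $\alpha_v$ and their $\beta_v$ are congruent for $v\in P$, and both are supercuspidal at the other places above $2$. By \S\ref{galois}(3), condition (S3) holds. Thus every congruence in $\Pi$ is safe, and by Theorem \ref{conn} we may replace $\pi$ by any member of $\Pi$ that we like.

We claim that for some member of $\Pi$ the $\lambda$-adic representation is not potentially ordinary at any $v\mid2$. Fix a small level $K=K^uK_u$ with $M=M(K,\theta)\neq0$. The rank of $M$ is $h:=\#X_K$. For $v\in P$, let $K'$ be obtained from $K$ by replacing $K_0(v^{n_v})$ by $K_0(v)$. It is also small, and contains the same scalars as $K$, so $\#X_{K'}=(\Nm v)^{1-n_v}h$.

Modulo any prime above $2$, every character of $\OO_v^{\times}$ factors through $k_v^{\times}$, so the reduction $\overline{\theta}$ extends to $K'$. As in Hida theory \cite{Hi}, $U_v$ then lowers the level. Indeed, for $j\geq2$ the conjugate of $K_0(v^j)$ by $\diag(\varpi,1)$ is a subgroup of $K_0(v^{j-1})$, with coset representatives $\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$ for $a$ mod $\varpi$. So $U_v$ takes $\overline{\theta}$-vectors for $K_0(v^j)$ to $\overline{\theta}$-vectors for $K_0(v^{j-1})$. Hence $U_v^{n_v-1}$ has rank at most $(\Nm v)^{1-n_v}h$ on the reduction of $M$. At most this many of the $h$ eigenvalues $\alpha_v$, counted with multiplicity, are units at the given prime.

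Apply this to both $\lambda$ and its complex conjugate $\overline{\lambda}$, noting that $\beta_v$ is a unit at $\lambda$ exactly when $\alpha_v$ is a unit at $\overline{\lambda}$. By (\ref{deep}), there is an eigenform for which none of the $\alpha_v,\beta_v$, for $v\in P$, is a unit at $\lambda$. This proves the claim.

\textbf{Step 6: joining the two forms.} The $\lambda$-adic representations of both forms are now potentially Barsotti--Tate, and not potentially ordinary, at every $v\mid2$. Apply Lemma \ref{DS} mod $\lambda$ once more, to introduce at every $v\mid2$ a type $\mathrm{R}_n$, the same for both forms. These congruences are safe by (S3).

Let $(K^u,\theta)$ consist of these types above $2$, the types $\mathrm{U}$ at $Q_1\cup Q_2$, and the groups $\GL_2(\OO_v)$ outside $\Sigma$. At the remaining places of $S\setminus\{u\}$ take the trivial character, of a subgroup small enough for both forms. Both forms belong to the resulting set $\Pi$. Every member of $\Pi$ is good, and is supercuspidal at all places above $2$. So every congruence in $\Pi$ is safe, by (S2) or (S3). Theorem \ref{conn}, with $\UU$ empty, completes the chain.
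\end{proof}

\begin{cor}\label{equiv}
The Rayuela conjecture \cite[Conjecture 1]{DP} holds over $F$ if and only if every continuous, irreducible, totally odd representation $G_F\rightarrow\GL_2(\overline{\FF}_{\ell})$, for every $\ell$, is modular.
\end{cor}
\begin{proof}
If all such representations are modular, Theorem \ref{main} supplies the chains. Conversely, as observed in \cite[\S 2]{DP}, one joins a given representation to a modular one and carries modularity back along the chain.
\end{proof}

\begin{remar}
The applications envisaged in \cite{DP} require the chain to remain safe after restriction to a given finite, totally real, Galois extension $F'/F$. This is easily arranged. The representations $\rho_{\pi,\lambda}$ stay irreducible over $F'$, so by \cite[Proposition 5.3.2]{BLGGT} we may ask for irreducibility over $F'(\zeta_{\ell})$ in Step 1, and over $F'(\zeta_{q_1})$ in Step 2. Take also $q_1,q_2>[F':F]$. In Proposition \ref{large} the projective image of $G_{F'}$ is then a normal subgroup of order divisible by $q_i$, so it contains $\PSL_2(\FF_{\ell^r})$. The local conditions in (S1)--(S3), with those in (S1) read as potential diagonalisability, are preserved by restriction.
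\end{remar}

\begin{remar}
The proof gives no bound for the length of the chain, or for the level at $u$ of the forms that it passes through.
\end{remar}

\end{document}
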